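# The Euler–Lagrange equation of Born–Infeld electrostatics with measure data

Claude

*Autonomous unpublished manuscript*

**Abstract.** The electrostatic Born–Infeld energy is minimized under the constraint $|Du|\le1$, and it is a long-standing problem to decide when the minimizer solves the Euler–Lagrange equation. We prove that it does for every integrable charge, and more generally for every measure that vanishes on $\mathcal H^{n-1}$-null sets. For $n\ge3$ the exponent $n-1$ is optimal. The equation also holds for every measure in a planar domain and for every nonnegative measure in $\mathbb R^n$, $n\ge3$. For a general finite measure in $\mathbb R^n$, the defect in the equation is an optimal transport of part of the charge along light segments. Finally, for two opposite point charges in dimension $n\ge3$, a weak solution exists if and only if their strength does not exceed a finite threshold.

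## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^n$ be open, $n\ge2$, and let $\rho=\rho^+-\rho^-$ be a signed Radon measure on $\Omega$. A locally Lipschitz function $u$ is *weakly spacelike* if $|Du|\le1$ a.e. Put
$$F(p)=1-\sqrt{1-|p|^2},\qquad w=w_u=(1-|Du|^2)^{-1/2}.$$
Such a function is a *weak solution* of the Born–Infeld (prescribed Lorentzian mean curvature) equation
$$-\operatorname{div}\frac{Du}{\sqrt{1-|Du|^2}}=\rho \tag{BI}$$
if $w\in L^1_{\rm loc}(\Omega)$ and $\int wDu\cdot D\eta=\int\eta\,d\rho$ for all $\eta\in \mathrm{Lip}_c(\Omega)$. It is a *local minimizer* if
$$\int\big(F(Dv)-F(Du)\big)\ge\int(v-u)\,d\rho$$
for every weakly spacelike $v$ such that $v-u$ has compact support in $\Omega$.

There are two standard minimization problems.

**(D)** $\Omega$ is a bounded domain, $\rho$ is finite, and $u$ minimizes $\int F(Dv)-\int v\,d\rho$ with a Dirichlet datum that admits a spacelike extension, as in [BS, BIMM].

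**(G)** $\Omega=\mathbb R^n$, $n\ge3$, and $u$ minimizes $\int F(Dv)-\langle\rho,v\rangle$ over $X$, where
$$Y=\{\eta\in L^{2n/(n-2)}: D\eta\in L^2\cap L^\infty\},\qquad X=\{v\in Y:|Dv|\le1\}.$$
Here $\langle\rho,\cdot\rangle$ is a linear functional on $Y$ that agrees with integration against $\rho$ on $\mathrm{Lip}_c$. Functions in $Y$ vanish at infinity. A unique minimizer exists, for instance, when $\rho$ belongs to
$$\mathcal Q=\{\text{finite signed measures}\}+L^{2n/(n+2)}(\mathbb R^n);$$
see [BdP, BIMM].

In both problems $u$ is a local minimizer with $w\in L^1_{\rm loc}$. For (D) the integrability is proved in [BIMM]. For (G) it is proved in [BdP] and recalled in Lemma 2.1.

Since $F$ is not differentiable at $|p|=1$, minimality does not directly give (BI). The question whether it does goes back to Bartnik and Simon [BS]. For general charges it was posed by Bonheure, d'Avenia and Pomponio [BdP].

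### 1.2 Previous results

The minimizer was known to solve (BI) in the following cases.

* Bounded charges in (D) [BS], and locally bounded or radial charges in (G) [BdP].
* Finitely many point charges under smallness conditions [KM, BCF]. No smallness is needed in the plane [KM].
* Charges in $L^q$ with $q>n$, in (G) [H, BI].
* Charges in $L^2_{\rm loc}$ with a global integrability condition, in (G), by Byeon, Ikoma, Malchiodi and Mari [BIMM]. In planar domains they treat $L^1\cap L^2_{\rm loc}$ densities plus a measure supported on a compact $\mathcal H^1$-null set.

The paper [BIMM] also gives a minimizer that is not a weak solution, for each $n\ge3$. It is obtained by taking a solution whose graph contains a light segment and adding opposite Dirac masses at the ends of that segment.

Recently De Filippis and Mingione [DM] excluded light segments for $\rho$ in the Lorentz space $L_{\rm loc}(n-1,s)$, $s<\infty$, and for $\rho\in L^1$ when $n=2$. They deduce weak solvability under the additional hypothesis $\rho\in L^2_{\rm loc}$. They also study the union $S$ of all light segments. They show that $w\in L^q_{\rm loc}$ implies $\mathcal H^{n-q/2}(S)=0$ if $q<n-1$ and $S=\emptyset$ if $q\ge n-1$, and that the closure of $S$ can have positive volume.

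To my knowledge, solvability for general $\rho\in L^q$ with $1\le q<2$ was open in every dimension $n\ge2$. So was solvability for general surface charges and for general nonnegative measures.

### 1.3 New results

Define the set of *light pairs*
$$\Gamma_u=\{(x,y): [x,y]\subset\Omega,\ \ u(y)-u(x)=|y-x|>0\}.$$
Let $S^-$ and $S^+$ be its projections on the first and second factor. These sets are $\sigma$-compact, and $S=S^-\cup S^+$ is the union of all light segments, endpoints included. We write $\nu\ll\mathcal H^s$ if $|\nu|$ vanishes on all $\mathcal H^s$-null Borel sets.

**Theorem 1.** *Let $u$ be a local minimizer for a Radon measure $\rho$, with $w\in L^1_{\rm loc}(\Omega)$. Then $\rho_u:=-\operatorname{div}(wDu)$ is a Radon measure, and the defect $\tau=\rho-\rho_u$ satisfies*
$$-\rho^-|_{S^-}\ \le\ \tau\ \le\ \rho^+|_{S^+}. \tag{1.1}$$
*Moreover $\mathcal H^{n-1}(S)=0$. In particular, $u$ is a weak solution in each of the following cases:*

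1. *$\rho\in L^1_{\rm loc}$, or more generally $\rho\ll\mathcal H^{n-1}$;*
2. *$u$ has no light segments;*
3. *$n=2$.*

The hypothesis on $w$ is necessary for $u$ to be a weak solution, and it holds automatically in (D) and (G).

We prove more generally that $w\in L^q_{\rm loc}$ implies $\mathcal H^{n-q}(S)=0$ (Proposition 4.1). This replaces the exponent $n-q/2$ of [DM] by the optimal one. For $n\ge3$, case 1 fails if $n-1$ is replaced by any smaller exponent (Corollary 6.2).

In the whole space we can describe the defect completely.

**Theorem 2.** *Let $u$ be a minimizer in (G).*

*(a) If at least one of $\rho^+,\rho^-$ is $\ll\mathcal H^{n-1}$, then $u$ is a weak solution. This holds in particular if $\rho\ge0$.*

*(b) If $\rho\in\mathcal Q$, there is a finite measure $\pi\ge0$ on $\Gamma_u$ with first marginal $\tau^-$ and second marginal $\tau^+$. It is an optimal plan for the cost $|x-y|$, and*
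$$\int|x-y|\,d\pi=\langle\rho,u\rangle-\int w|Du|^2 .$$

*(c) If $\rho\in\mathcal Q$, the charges in $\mathcal Q$ whose minimizer is $u$ are exactly*
$$\rho_u+\int(\delta_y-\delta_x)\,d\pi(x,y),\qquad \pi\ge0\text{ a finite measure on }\Gamma_u .$$
*The function $u$ solves (BI) for such a charge if and only if $\pi=0$.*

Thus the mechanism found in [BIMM] is, up to superposition, the only way in which (BI) can fail. The measure $\rho_u$ plays the role of the reduced measure of Brezis, Marcus and Ponce [BMP]. Failure occurs already for two point charges in vacuum.

**Theorem 3.** *For $n\ge3$ there is $a_n\in(0,\infty)$ with the following property. Let $P\ne Q$, $a>0$ and $\rho=a(\delta_P-\delta_Q)$. Then (BI) has a weak solution in $\mathbb R^n$ vanishing at infinity if and only if*
$$a\le a_n|P-Q|^{n-1}.$$
*For $a\ge a_n|P-Q|^{n-1}$ the minimizer does not depend on $a$, and $[Q,P]$ is a light segment.*

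Theorem 3 contradicts the existence statement of [Ki] for point charges of arbitrary signs and magnitudes in $\mathbb R^3$. The nonexistence for large $a$ can be checked from Lemmas 6.1 and 6.3 alone. They are elementary and do not use the rest of the paper.

### 1.4 Method

The defect can be described using the approach of Azevedo, Rodrigues and Santos [ARS] to linear problems with a gradient constraint and $L^1$ data (see also [AS]). They turn the variational inequality into an exact equation by allowing a nonnegative Lagrange multiplier in $(L^\infty)'$, that is, a finitely additive measure. In problem (G) this equation reads
$$-\operatorname{div}\big((w+\lambda)Du\big)=\rho,\qquad\lambda\ge0,\qquad\lambda\,(1-|Du|)=0,$$
and the question becomes whether $\lambda=0$.

We estimate the contribution of the multiplier directly, without any regularity theory for $u$. The sign and complementarity conditions amount to an inequality that makes sense locally. The new step is to test it with the largest $1$-Lipschitz function below $u+\varepsilon\varphi$. Semiconcavity of this envelope bounds the error by $\varepsilon$ times the integral of $w$ over a set that shrinks to a null set.

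## 2. The multiplier

For a local minimizer with $w\in L^1_{\rm loc}$, define
$$T(\eta)=\int\eta\,d\rho-\int wDu\cdot D\eta,\qquad\eta\in\mathrm{Lip}_c(\Omega).$$
The next lemma is essentially contained in [BdP, BIMM].

**Lemma 2.1.** *If $v$ is weakly spacelike and $v-u$ has compact support, then*
$$T(v-u)\le0. \tag{2.1}$$
*In (G) one has $w|Du|^2\in L^1$ and $w\in L^1_{\rm loc}$. The formula $T(\eta)=\langle\rho,\eta\rangle-\int wDu\cdot D\eta$ then defines $T$ on $Y$, and (2.1) holds for all $v\in X$.*

*Proof.* Since $w<\infty$ a.e. and $F$ is convex, the quotients
$$t^{-1}\big(F(Du+tD(v-u))-F(Du)\big)$$
decrease a.e. to $wDu\cdot D(v-u)$ as $t\downarrow0$. They lie between this integrable function and $F(Dv)-F(Du)$. Minimality and dominated convergence give (2.1).

In (G), compare $u$ with $(1-t)u$. Monotone convergence gives $\int w|Du|^2\le\langle\rho,u\rangle$. Since $w\le1+w|Du|^2$, we get $w\in L^1_{\rm loc}$ and $wDu\in L^1+L^2$. So $T$ is defined on $Y$, and the first argument applies to every $v\in X$. ∎

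**Proposition 2.2.** *In (G) there is $\lambda\in L^\infty(\mathbb R^n)'$ with $\lambda\ge0$ and $\lambda\,(1-|Du|)=0$ such that*
$$T(\eta)=\langle\lambda,Du\cdot D\eta\rangle\quad\text{for all }\eta\in Y,\qquad\|\lambda\|=T(u). \tag{2.2}$$

*Proof.* Put $M=T(u)$. By (2.1), $M\ge0$ and $|T(\eta)|\le M\|D\eta\|_\infty$ on $Y$. The Hahn–Banach theorem gives $\Lambda\in L^\infty(\mathbb R^n;\mathbb R^n)'$ with $\|\Lambda\|\le M$ and $\Lambda(D\eta)=T(\eta)$.

Set $\langle\lambda,f\rangle=\Lambda(fDu)$. Then $\|\lambda\|\le M=\langle\lambda,1\rangle$, so $\lambda\ge0$ and $\|\lambda\|=M$.

For a bounded vector field $\xi$, let $\zeta=\xi-(\xi\cdot Du)Du$. If $2|t|\|\xi\|_\infty\le1$, then
$$|Du+t\zeta|^2=|Du|^2+2t(\xi\cdot Du)(1-|Du|^2)+t^2|\zeta|^2\le1+t^2\|\zeta\|_\infty^2 .$$
Hence $M+t\Lambda(\zeta)\le M+O(t^2)$ for both signs of $t$, and $\Lambda(\zeta)=0$. This says that $\Lambda(\xi)=\langle\lambda,Du\cdot\xi\rangle$, which proves (2.2).

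The choice $\xi=Du$ gives $\langle\lambda,1-|Du|^2\rangle=0$. Since $\lambda\ge0$ and $0\le 1-|Du|\le1-|Du|^2$, it follows that $\lambda\,(1-|Du|)=0$. ∎

Conversely, the properties of $\lambda$ give $T(v-u)=\langle\lambda,Du\cdot Dv-1\rangle\le0$. So (2.1) is the local form of the multiplier rule.

We will use the truncations $G_s(t)=\operatorname{sign}(t)(|t|-s)^+$, $s>0$. If $\eta$ is Lipschitz and vanishes at infinity, then $G_s(\eta)\in\mathrm{Lip}_c$ and $DG_s(\eta)=\mathbf 1_{\{|\eta|>s\}}D\eta$ a.e.

**Lemma 2.3.** *Let $n\ge3$. A weak solution $u\in X$ with $\rho\in\mathcal Q$ is the minimizer in (G). If $\rho$ is finite, every weak solution in $\mathbb R^n$ vanishing at infinity belongs to $X$.*

*Proof.* For $v\in X$, convexity and the equation give
$$\int_{\{|v-u|>s\}}\big(F(Dv)-F(Du)\big)\ge\int wDu\cdot DG_s(v-u)=\int G_s(v-u)\,d\rho.$$
Letting $s\downarrow0$ proves the first claim.

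For the second, test with $G_s(u)$ to get $\int|DG_s(u)|^2\le\|u\|_\infty|\rho|(\mathbb R^n)$. Then apply Sobolev's inequality and Fatou's lemma. ∎

## 3. The defect is a measure

In this section we prove (1.1). Let $u$ be as in Theorem 1, and let $B$ be an open ball with $\bar B\subset\Omega$. Then $u$ is $1$-Lipschitz on $\bar B$.

Fix $\varphi\in\mathrm{Lip}_c(B)$ with $\varphi\ge0$ and $|D\varphi|\le1$. For $\varepsilon>0$ and $x\in\bar B$, set
$$v_\varepsilon(x)=\min_{y\in\bar B}\big(u(y)+\varepsilon\varphi(y)+|x-y|\big),\qquad h_\varepsilon=u+\varepsilon\varphi-v_\varepsilon,\qquad E_\varepsilon=\{h_\varepsilon>0\}.$$
The function $v_\varepsilon$ is $1$-Lipschitz and $u\le v_\varepsilon\le u+\varepsilon\varphi$. Hence
$$0\le h_\varepsilon\le\varepsilon\varphi, \tag{3.1}$$
and $E_\varepsilon$ is an open subset of $\operatorname{supp}\varphi$. Extended by $u$ outside $B$, the function $v_\varepsilon$ is admissible in (2.1).

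Call $y$ a *foot* of $x$ if it attains the minimum. For a foot $y$,
$$h_\varepsilon(x)=\varepsilon\big(\varphi(x)-\varphi(y)\big)-\big(|x-y|-u(x)+u(y)\big), \tag{3.2}$$
and the last bracket is nonnegative. In particular,
$$h_\varepsilon(x)\le\varepsilon|x-y|. \tag{3.3}$$

**Lemma 3.1.** *As $\varepsilon\downarrow0$:*

*(i) $h_\varepsilon(x)/\varepsilon\to0$ for every $x\in B\setminus S^+$;*

*(ii) $\int_{E_\varepsilon}w\to0$.*

*Proof.* (i) Let $y_\varepsilon$ be a foot of $x$. Since $h_\varepsilon\ge0$, (3.2) shows that every cluster point $y$ of $y_\varepsilon$ satisfies $u(x)-u(y)=|x-y|$. If $x\notin S^+$, this forces $y=x$. Now use (3.3).

(ii) At almost every $x\in B$, the function $u$ is differentiable with $|Du(x)|<1$. For such $x$ there are $\kappa>0$ and $0<r<\operatorname{diam}B$ with
$$u(x)-u(y)\le(1-\kappa)|x-y|\qquad\text{whenever } |x-y|\le r.$$
For the other $y\in\bar B$, splitting the segment $[x,y]$ at distance $r$ from $x$ gives $u(x)-u(y)\le|x-y|-\kappa r$. Therefore
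$$\sup_{y\in\bar B\setminus\{x\}}\frac{u(x)-u(y)}{|x-y|}<1 .$$
On the other hand, if $x\in E_\varepsilon$, then by (3.2) a foot $y$ of $x$ satisfies $u(x)-u(y)>(1-\varepsilon)|x-y|$. So $x\notin E_\varepsilon$ for all small $\varepsilon$. Since $w\in L^1(B)$, dominated convergence applies. ∎

The next lemma is the main estimate.

**Lemma 3.2.** $\displaystyle\int_{E_\varepsilon}w^{-1}\le2(n+1)\,\varepsilon\int_{E_\varepsilon}w .$

*Proof.* Drop the subscript $\varepsilon$ and assume $E\ne\emptyset$.

*Step 1: $|Dv|=1$ a.e. in $E$.* At $x\in E$, the function $v$ is touched from above by a cone of slope one whose vertex is a foot of $x$. By (3.3) this vertex is not $x$. So $|Dv(x)|=1$ if $v$ is differentiable at $x$.

*Step 2: $\Delta v$ is a Radon measure in $E$, and*
$$h\,\Delta v\le n\varepsilon\,dx\quad\text{in }E. \tag{3.4}$$
Fix $x_0\in E$ and $\theta\in(0,1)$, and put $R=\theta h(x_0)/\varepsilon$. Choose a ball $V\subset E$ centred at $x_0$, so small that
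$$h/\varepsilon\ge R+\operatorname{diam}V\quad\text{and}\quad h\le h(x_0)/\theta\qquad\text{on }V.$$
By (3.3), every foot of a point of $V$ has distance at least $R$ from $V$. Thus, on $V$, the function $v$ is an infimum of functions $c+|\cdot-y|$ whose Hessians are at most $R^{-1}I$.

It follows that $v-|x|^2/(2R)$ is concave on $V$. So $\Delta v$ is a measure there, with $\Delta v\le (n/R)\,dx$. Consequently $h\Delta v\le n\varepsilon\theta^{-2}dx$ on $V$. Since $x_0$ and $\theta$ are arbitrary, (3.4) follows.

*Step 3: integration by parts.* For $s>0$, the function $(h-s)^+$ is Lipschitz with compact support in $E$. By (3.4),
$$-\int_{\{h>s\}}Dv\cdot Dh=\int (h-s)^+\,d(\Delta v)\le n\varepsilon|E| .$$
Letting $s\downarrow0$ gives $-\int_EDv\cdot Dh\le n\varepsilon|E|$. By Step 1, a.e. in $E$,
$$-Dv\cdot Dh=1-Dv\cdot Du-\varepsilon Dv\cdot D\varphi\ge1-|Du|-\varepsilon .$$
Since $w^{-2}\le2(1-|Du|)$, we obtain
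$$\frac1{|E|}\int_Ew^{-2}\le k:=2(n+1)\varepsilon .$$
By Jensen's inequality, the mean of $w^{-1}$ over $E$ is at most $k^{1/2}$, and the mean of $w$ is at least $k^{-1/2}$. Hence $\int_Ew^{-1}\le k\int_Ew$. ∎

**Proof of (1.1).** Since $v_\varepsilon-u=\varepsilon\varphi-h_\varepsilon$, inequality (2.1) gives
$$\varepsilon T(\varphi)\le T(h_\varepsilon)=\int h_\varepsilon\,d\rho-\int_{E_\varepsilon}wDu\cdot Dh_\varepsilon .$$
Here we used that $Dh_\varepsilon=0$ a.e. outside $E_\varepsilon$. Moreover,
$$-Du\cdot Dh_\varepsilon=Du\cdot Dv_\varepsilon-|Du|^2-\varepsilon Du\cdot D\varphi\le w^{-2}+\varepsilon .$$
Lemma 3.2 therefore yields
$$T(\varphi)\le\int\frac{h_\varepsilon}{\varepsilon}\,d\rho^++(2n+3)\int_{E_\varepsilon}w .$$
Let $\varepsilon\downarrow0$. By (3.1), Lemma 3.1 and dominated convergence,
$$T(\varphi)\le\int_{S^+}\varphi\,d\rho^+ .$$
By homogeneity and a partition of unity, this holds for every nonnegative $\varphi\in\mathrm{Lip}_c(\Omega)$.

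Apply the same result to $(-u,-\rho)$, which exchanges $S^+$ and $S^-$. This gives $-T(\varphi)\le\int_{S^-}\varphi\,d\rho^-$. By the Riesz representation theorem, $T$ is given by a Radon measure $\tau$ satisfying (1.1). ∎

The set $S$ is Lebesgue-null, because $|Du|=1$ at every point of $S$ where $u$ is differentiable. So the case $\rho\in L^1_{\rm loc}$ of Theorem 1 is already proved.

## 4. The size of the light set

**Proposition 4.1.** *Let $u$ be weakly spacelike in $\Omega$, with $w\in L^q_{\rm loc}$ for some $1\le q\le n-1$. Then $\mathcal H^{n-q}(S)=0$.*

*Proof.* Fix $\ell>0$ and a closed ball $B$ whose concentric double lies in $\Omega$. Let $Z$ be the compact set of midpoints of light segments of length $2\ell$ contained in $B$. For $x\in Z$, choose a unit vector $e(x)$ such that
$$x\pm\ell e(x)\in B,\qquad u(x\pm\ell e(x))=u(x)\pm\ell.$$
We will twice use the inequality
$$|b+z|+|b-z|\le2\sqrt{|b|^2+|z|^2}. \tag{4.1}$$

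*Step 1: the directions are Lipschitz.* This is a familiar property of transport rays; see [CFM]. Let $x,x'\in Z$ have directions $e,e'$. Then
$$4\ell=\big[u(x+\ell e)-u(x'-\ell e')\big]+\big[u(x'+\ell e')-u(x-\ell e)\big]\le2\sqrt{\ell^2|e+e'|^2+|x-x'|^2}.$$
Since $|e+e'|^2=4-|e-e'|^2$, this gives
$$|e(x)-e(x')|\le|x-x'|/\ell. \tag{4.2}$$

*Step 2: $w$ is large on average near a light segment.* Let $x\in Z$, $e=e(x)$ and $|z|<r/4$, with $r$ small. Compare $u$ at $x+z\pm\frac\ell2e$ with its values at $x\pm\ell e$. By (4.1),
$$u\big(x+z+\tfrac\ell2e\big)-u\big(x+z-\tfrac\ell2e\big)\ge2\ell-\big|\tfrac\ell2e-z\big|-\big|\tfrac\ell2e+z\big|\ge\ell-\frac{2|z|^2}{\ell}.$$
Also $w^{-2}\le2(1-Du\cdot e)$. Hence the mean of $w^{-2}(x+z+te)$ over $|t|<\ell/2$, $|z|<r/4$ is at most $r^2/(4\ell^2)$. By Jensen's inequality,
$$\frac1\ell\int_{-\ell/2}^{\ell/2}\Big(\int_{B_{r/4}(x+te)}w^q\Big)dt\ge|B_{r/4}|\Big(\frac{2\ell}r\Big)^q=c\,r^{n-q}, \tag{4.3}$$
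where $c=c(n,q,\ell)>0$.

*Step 3: counting.* Let $x_1,\dots,x_N$ be a maximal $r$-separated subset of $Z$. By (4.2), for each $|t|\le\ell/2$ the points $x_i+te(x_i)$ are $r/2$-separated. So the open balls $B_{r/4}(x_i+te(x_i))$ are disjoint. They lie in the $r$-neighbourhood $K_r$ of
$$K=\{x+te(x):x\in Z,\ |t|\le\ell/2\}.$$
This set is compact, and it is Lebesgue-null because $K\subset S$. Summing (4.3) gives
$$cNr^{n-q}\le\int_{K_r}w^q\longrightarrow0\qquad(r\to0).$$
The $N$ balls $B_r(x_i)$ cover $Z$, so $\mathcal H^{n-q}(Z)=0$.

*Step 4: endpoints.* By (4.2), the sets $\{x\pm\ell e(x):x\in Z\}$ are Lipschitz images of $Z$, so they are also $\mathcal H^{n-q}$-null. Every point of $S$ is an endpoint of arbitrarily short light segments of rational length. Hence countably many such sets cover $S$. ∎

**End of the proof of Theorem 1.** Proposition 4.1 with $q=1$ gives $\mathcal H^{n-1}(S)=0$. For $n=2$ this forces $S=\emptyset$, as was already shown in [DM]. In each of the three cases $|\rho|(S)=0$, so $\tau=0$ by (1.1). ∎

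**Remark.** For global minimizers with $\rho\in L^q(\mathbb R^n)$ and $2\le q<n-1$, it is shown in [DM] that $w\in L^q_{\rm loc}$ and $\dim_{\mathcal H}S\le n-2$. Under their hypotheses, Proposition 4.1 gives $\mathcal H^{n-q}(S)=0$. The bound $n-q$ was conjectured in [BIMM] for the closure of $S$, for which it is false [DM].

## 5. Proof of Theorem 2

Let $\lambda$ be the multiplier of Proposition 2.2, and let $\chi_R(x)=\min\{1,(2-|x|/R)^+\}$. By (2.2),
$$\Big|\int\chi_R\,d\tau\Big|=|\langle\lambda,Du\cdot D\chi_R\rangle|\le\|\lambda\|/R. \tag{5.1}$$

**(a)** By Theorem 1, the measure $\tau$ has a sign. Since $\chi_R\uparrow1$, (5.1) and monotone convergence give $\tau=0$.

**(b)** We have $|\tau|\le|\rho|\big|_S$, and $S$ is Lebesgue-null. Since $\rho\in\mathcal Q$, the measure $\tau$ is finite. By (5.1), $\tau^+$ and $\tau^-$ have the same mass.

Let $\psi$ be bounded and $1$-Lipschitz. By (2.2),
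$$\int\chi_R\psi\,d\tau\le\|\lambda\|\,(1+\|\psi\|_\infty/R),$$
so $\int\psi\,d\tau\le\|\lambda\|$. Equality holds for $\psi=u$, because dominated convergence gives
$$\int u\,d\tau=\lim_{s\downarrow0}T(G_s(u))=T(u)=\|\lambda\|.$$

We now use the Kantorovich–Rubinstein theorem [V, Theorems 1.3 and 1.14]. It states that the minimum of $\int|x-y|\,d\pi$ over couplings $\pi$ of $\tau^-$ and $\tau^+$ is attained, and equals the supremum of $\int\psi\,d\tau$ over bounded $1$-Lipschitz $\psi$. An optimal $\pi$ therefore satisfies
$$\int|x-y|\,d\pi=T(u)=\int\big(u(y)-u(x)\big)\,d\pi .$$
Since $u$ is $1$-Lipschitz, $u(y)-u(x)=|x-y|$ holds $\pi$-a.e. The diagonal is $\pi$-null because $\tau^+\perp\tau^-$. So $\pi$ is concentrated on $\Gamma_u$.

**(c)** The measure $\rho_u$ depends only on $u$. By (b), every charge in $\mathcal Q$ with minimizer $u$ has the stated form.

Conversely, $\rho_u=\rho-\tau$ belongs to $\mathcal Q$, and $u$ is a weak solution for $\rho_u$. By Lemma 2.3, $u$ is the minimizer for $\rho_u$. If $\pi\ge0$ is a finite measure on $\Gamma_u$ and $v\in X$, then
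$$\int\big(v(y)-v(x)\big)\,d\pi\le\int|x-y|\,d\pi=\int\big(u(y)-u(x)\big)\,d\pi .$$
So $u$ remains the minimizer after $\int(\delta_y-\delta_x)\,d\pi$ is added to the charge. If $\pi\ne0$, the right-hand side is positive. The added measure is then nonzero, and (BI) fails. ∎

## 6. Sharpness and two point charges

The following construction extends the example of [BIMM], which is modelled on the function $t(1-|y|^2)$. Write points of $\mathbb R^n$ as $(t,y)\in\mathbb R\times\mathbb R^{n-1}$.

**Lemma 6.1.** *Let $C\subset\mathbb R^{n-1}$ be compact and nonempty, and let $d=\operatorname{dist}(\cdot,C)$. Assume $1/d\in L^1_{\rm loc}(\mathbb R^{n-1})$. Then there are $\ell>0$ and a compactly supported weak solution $U$ of (BI) in $\mathbb R^n$, with charge $\mu\in L^1(\mathbb R^n)$, such that $U(t,y)=t$ on $[-\ell,\ell]\times C$.*

For $n\ge3$ the hypothesis holds with $C=\{0\}$.

*Proof.* Let $\tilde d$ be a regularized distance to $C$ [St, Chapter VI, §2]. It is smooth off $C$ and comparable to $d$, with $|D\tilde d|\le c$ and $|D^2\tilde d|\le c/d$. For $C=\{0\}$ one can take $\tilde d=|y|$.

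Choose a smooth nonincreasing $\theta$ with $\theta(s)=1-s$ for $s\le\frac12$ and $\theta(s)=0$ for $s\ge2$. Put $g=\theta(\tilde d^{\,2})$. Then $g$ is Lipschitz with compact support, $0\le g\le1$, and $g=1$ on $C$. Off the null set $C$ it is smooth, and for some constant $A$,
$$|D^2g|\le A,\qquad|Dg|^2\le A(1-g),\qquad(1-g)^{-1/2}\le A(1+1/d).$$

Choose $f\in C_c^\infty(\mathbb R)$ such that $|f'|\le1$, $f(t)=t$ on some interval $[-\ell,\ell]$, and $f'$ is piecewise monotone with finitely many pieces. Replacing $f$ by $Lf(\cdot/L)$ with $L$ small, we may assume $A\|f\|_\infty^2\le\frac12$. Set $U(t,y)=f(t)g(y)$.

*The bound on $w_U$.* We have $f^2|Dg|^2\le\frac12(1-g)\le\frac12(1-f'^2g^2)$. Therefore
$$1-|DU|^2\ge\tfrac12(1-f'^2g^2)\ge\tfrac12(1-g). \tag{6.1}$$
So $U$ is weakly spacelike, $w_U\le c(1+1/d)\in L^1_{\rm loc}$, and $w_U|Dg|\le c$.

*Integrability of the charge.* Off $\mathbb R\times C$, define
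$$\mu=-\operatorname{div}(w_UDU)=-w_U\Delta U-w_U^3\,D^2U(DU,DU).$$
Here $\Delta U$ is bounded, and
$$D^2U(DU,DU)=f''f'^2g^3+2ff'^2g|Dg|^2+f^3D^2g(Dg,Dg).$$
By (6.1),
$$|\mu|\le c\,w_U+c\,\frac{|f''|g}{(1-f'^2g^2)^{3/2}}=c\,w_U+c\,\Big|\partial_t\frac{f'g}{\sqrt{1-f'^2g^2}}\Big| .$$
Because $f'$ is piecewise monotone, the integral in $t$ of the last term is at most $c(1-g^2)^{-1/2}\le c(1+1/d)$. Since $\mu$ has compact support, $\mu\in L^1$.

*The equation across $\mathbb R\times C$.* Let $\eta\in\mathrm{Lip}_c(\mathbb R^n)$ and $\zeta_r(y)=\min\{1,(d(y)/r-1)^+\}$. Test the classical equation with $\eta\zeta_r$. The term containing $D\zeta_r$ involves only the bounded field $w_UfDg$. It is therefore at most
$$\frac cr\,|\{d\le2r\}|\le2c\int_{\{d\le2r\}}\frac{dy}d\longrightarrow0\qquad(r\to0).$$
The other terms converge by dominated convergence. So $U$ is a weak solution. ∎

**Corollary 6.2.** *Let $n\ge3$ and $0\le s<n-1$. There is a compactly supported finite measure $\rho\ll\mathcal H^s$ whose minimizer in (G) is not a weak solution.*

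*Proof.* Choose $\alpha$ with $\max\{s-1,0\}<\alpha<n-2$. Let $C\subset\mathbb R^{n-1}$ be a self-similar Cantor set of dimension $\alpha$, with its natural probability measure $\nu$. Then $\nu(B_r)\le cr^\alpha$ and $|\{d\le r\}|\le cr^{n-1-\alpha}$ for $r\le1$. Since $n-1-\alpha>1$, Lemma 6.1 applies. Put
$$\rho=\mu+\big(\operatorname{sign}(t)\mathbf 1_{\{|t|<\ell\}}\,dt\big)\otimes\nu .$$
The variation of the second term on a ball of radius $r$ is at most $cr^{1+\alpha}$, so $\rho\ll\mathcal H^s$.

That term is a nontrivial superposition of the measures $\delta_{(t,y)}-\delta_{(-t,y)}$ with $0<t<\ell$ and $y\in C$. These correspond to light pairs of $U$. By Lemma 2.3 and Theorem 2(c), $U$ is the minimizer for $\rho$ and does not solve (BI) for $\rho$. ∎

For $1\le q<n-1$ and $0<\alpha<n-1-q$, the same construction gives $w_U\in L^q_{\rm loc}$ and $\dim_{\mathcal H}S\ge1+\alpha$. So the exponent in Proposition 4.1 is also optimal.

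Now let $n\ge3$ and $P\ne Q$. Apply Lemma 6.1 with $C=\{0\}$, followed by a dilation $U\mapsto LU(\cdot/L)$ and a rigid motion. This gives a compactly supported weak solution $U$, with charge $\mu\in L^1$, such that
$$U(P)-U(Q)=|P-Q| .$$

**Lemma 6.3.** *Let $\rho_0$ be a finite measure. There is at most one $a>\|\mu\|_{L^1}+|\rho_0|(\mathbb R^n)$ for which (BI) with $\rho=\rho_0+a(\delta_P-\delta_Q)$ has a weak solution vanishing at infinity.*

*Proof.* Let $u$ be such a solution. We claim that $u(P)-u(Q)=|P-Q|$.

If not, then $z=u-U$ satisfies $z(P)<z(Q)$. Choose a nondecreasing $\beta\in C^1(\mathbb R)$ with $\beta(0)=0$ and $\int\beta'=1$, such that $\beta'$ has compact support in $(z(P),z(Q))\setminus\{0\}$. Then
$$|\beta|\le1,\qquad\beta(z(Q))-\beta(z(P))=1,\qquad\beta(z)\in\mathrm{Lip}_c(\mathbb R^n).$$
Test the equations for $u$ and $U$ with $\beta(z)$ and subtract. Since $DF$ is monotone,
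$$0\le\int\beta'(z)\,(w_uDu-w_UDU)\cdot(Du-DU)=\int\beta(z)\,d\rho-\int\beta(z)\mu\le-a+|\rho_0|(\mathbb R^n)+\|\mu\|_{L^1}.$$
The right-hand side is negative, which proves the claim.

Suppose now that $u$ and $u'$ are solutions for two values $a,a'$ in the given range. By the claim, $u-u'$ takes the same value at $P$ and $Q$. Testing both equations with $G_s(u-u')$ gives
$$\int_{\{|u-u'|>s\}}(w_uDu-w_{u'}Du')\cdot(Du-Du')=0\qquad\text{for all }s>0.$$
Since $DF$ is strictly monotone, $u=u'$. Hence $a=a'$. ∎

The same proof applies with zero boundary values in any bounded domain containing $\operatorname{supp}U$. So (BI) can also fail in (D) for two point charges alone.

**Proof of Theorem 3.** For $a\ge0$, let $u_a$ be the minimizer for $a(\delta_P-\delta_Q)$. By Lemma 2.3, a weak solution vanishing at infinity exists if and only if $u_a$ is one. Call $a$ *bad* otherwise. Bad values exist by Lemma 6.3.

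Let $a$ be bad. By (1.1), $\tau^+\le a\delta_P$ and $\tau^-\le a\delta_Q$. The plan in Theorem 2(b) is therefore $b\,\delta_{(Q,P)}$ with $0<b\le a$. Hence $(Q,P)$ is a light pair of $u_a$, and
$$\rho_{u_a}=a_*(\delta_P-\delta_Q),\qquad a_*=a-b\in[0,a).$$
By Theorem 2(c), $u_{a'}=u_a$ for every $a'\ge a_*$, and every $a'>a_*$ is bad.

In particular, all bad values have the same minimizer, and so they give the same number $a_*$. Every bad value exceeds $a_*$, so the set of bad values is exactly $(a_*,\infty)$. Also $a_*>0$, because $u_{a_*}$ has a light segment whereas $u_0=0$.

Finally, the map $u\mapsto Lu(\cdot/L)$ sends weak solutions for $(a,P,Q)$ to weak solutions for $(L^{n-1}a,LP,LQ)$. Together with invariance under rigid motions, this gives $a_*=a_n|P-Q|^{n-1}$. ∎

## References

[ARS] A. Azevedo, J. F. Rodrigues, L. Santos, *On a class of nonlocal problems with fractional gradient constraint*, arXiv preprint, February 2022.

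[AS] A. Azevedo, L. Santos, *Lagrange multipliers and transport densities*, J. Math. Pures Appl. 108 (2017).

[BS] R. Bartnik, L. Simon, *Spacelike hypersurfaces with prescribed boundary values and mean curvature*, Comm. Math. Phys. 87 (1982), 131–152.

[BCF] D. Bonheure, F. Colasuonno, J. Földes, *On the Born–Infeld equation for electrostatic fields with a superposition of point charges*, Ann. Mat. Pura Appl. 198 (2019); arXiv:1707.07517.

[BdP] D. Bonheure, P. d'Avenia, A. Pomponio, *On the electrostatic Born–Infeld equation with extended charges*, Comm. Math. Phys. 346 (2016), 877–906.

[BI] D. Bonheure, A. Iacopetti, *A sharp gradient estimate and $W^{2,q}$ regularity for the prescribed mean curvature equation in the Lorentz–Minkowski space*, Arch. Ration. Mech. Anal. 247 (2023).

[BMP] H. Brezis, M. Marcus, A. C. Ponce, *Nonlinear elliptic equations with measures revisited*, in Ann. of Math. Stud. 163, Princeton University Press, 2007.

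[BIMM] J. Byeon, N. Ikoma, A. Malchiodi, L. Mari, *Existence and regularity for prescribed Lorentzian mean curvature hypersurfaces, and the Born–Infeld model*, Ann. PDE 10 (2024); arXiv:2112.11283.

[CFM] L. Caffarelli, M. Feldman, R. McCann, *Constructing optimal maps for Monge's transport problem as a limit of strictly convex costs*, J. Amer. Math. Soc. 15 (2002), 1–26.

[DM] C. De Filippis, G. Mingione, *Light rays of Lorentzian graphs and the Born–Infeld model*, arXiv:2609.25449.

[H] A. Haarala, *The electrostatic Born–Infeld equations with integrable charge densities*, arXiv:2006.08208.

[Ki] M. K.-H. Kiessling, *On the quasi-linear elliptic PDE $-\nabla\cdot(\nabla u/\sqrt{1-|\nabla u|^2})=4\pi\sum_ka_k\delta_{s_k}$ in physics and geometry*, Comm. Math. Phys. 314 (2012), 509–523; correction, ibid. 364 (2018).

[KM] A. A. Klyachin, V. M. Miklyukov, *Existence of solutions with singularities for the maximal surface equation in Minkowski space*, Russian Acad. Sci. Sb. Math. 80 (1995).

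[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton University Press, 1970.

[V] C. Villani, *Topics in Optimal Transportation*, American Mathematical Society, 2003.
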